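\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\pd}{\partial}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
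\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}

\title{Simply connected plates with prescribed eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which finite sequences can be the lowest eigenvalues of a simply connected clamped plate. We prove that a nondecreasing list of positive numbers, with arbitrary repetitions, is the beginning of the spectrum of a simply connected planar domain with analytic boundary whenever the ratio of its extreme terms is below the optimal Payne--P\'olya--Weinberger constant. This threshold is sharp. The result holds for the vibration problem, the buckling problem and the Stokes operator. It rests on an explicit construction of simply connected domains whose harmonic Bergman kernel vanishes at every pair taken from an arbitrarily large set of boundary points.
\end{abstract}
\maketitle

\section{Introduction}

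The modes of vibration and the buckling modes of a clamped plate $\Om\subset\RR^2$ are the solutions of the problems
\begin{align}
\De^2u&=\la u\quad\text{in }\Om\,, & u=\pd_\nu u&=0\quad\text{on }\pd\Om\,,\label{plate}\\
\De^2u&=-\la\De u\quad\text{in }\Om\,, & u=\pd_\nu u&=0\quad\text{on }\pd\Om\,.\label{buckling}
\end{align}
We fix either of them and write $0<\la_1(\Om)\leq\la_2(\Om)\leq\dots$ for its eigenvalues, repeated according to multiplicity. Our subject is the inverse problem of finding a plate without holes whose first $N$ eigenvalues are given in advance.

For second order operators, problems of this kind go back to Colin de Verdi\`ere \cite{CdV87,CdV88}, who prescribed any finite part of the Laplace spectrum of a closed manifold, and of the Neumann spectrum of a Euclidean domain, in dimension at least three. In the same dimensions, Chen, Long and Zhang~\cite{CLZ1} have recently prescribed the multiplicities of the higher Dirichlet eigenvalues of star-shaped domains. Nothing of the sort is possible for a planar membrane, because the multiplicity of its $k^{\mathrm{th}}$ eigenvalue is bounded in terms of~$k$. This was discovered by Cheng~\cite{Cheng} for closed surfaces; see~\cite{Na} and, for the optimal bound in the plane,~\cite{CLZ2}.

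Much less has been published on plates. The first eigenvalue of an annulus can be multiple, as shown by Coffman, Duffin and Shaffer~\cite{CDS} for~\eqref{plate} and by Buoso and Parini~\cite{BP} for~\eqref{buckling}, and the computations of Brown, Davies, Jimack and Mihajlovi\'c~\cite{BDJM} point to a double first eigenvalue on certain symmetric dumbbells. On the other hand, the values of the eigenvalues are certainly not free. Set
\[
\Theta:=\sup_D\frac{\la_2(D)}{\la_1(D)}\,,
\]
where $D$ ranges over the smooth, bounded, simply connected planar domains. Payne, P\'olya and Weinberger~\cite{PPW} proved that $\Theta\leq9$ for~\eqref{plate} and $\Theta\leq3$ for~\eqref{buckling}. The disk shows that $\Theta>4.33$ and $\Theta>1.79$, respectively.

We will show that below this threshold the eigenvalues of a simply connected plate satisfy no constraint at all, either on their values or on their multiplicities. By an {\em analytic Jordan domain}\/ we mean the interior of a regular, real analytic, simple closed curve.

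\begin{theorem}\label{T.main}
Let $0<\mu_1\leq\mu_2\leq\dots\leq\mu_N<\La<\Theta\mu_1$. Then there is an analytic Jordan domain $\Om$ such that
\[
\la_k(\Om)=\mu_k\quad\text{for }1\leq k\leq N\,,\qquad\la_{N+1}(\Om)>\La\,.
\]
\end{theorem}

By its definition, $\Theta$ cannot be replaced by a larger constant, even when $N=2$. In Section~\ref{S.appl} we will see that the area of $\Om$ can be prescribed too, and that the list can be inserted in the spectrum of a given plate. We will also deduce the following statement about plane viscous flows:

\begin{theorem}\label{T.Stokes}
Every list $0<\mu_1\leq\dots\leq\mu_N\leq1.79\,\mu_1$ consists of the first $N$ eigenvalues of the Stokes operator, with no-slip boundary conditions, on some analytic Jordan domain. Moreover, the multiplicities of any finite number of its lowest distinct eigenvalues can be chosen at will.
\end{theorem}

For a strictly increasing list, Theorem~\ref{T.main} is easy: one joins $N$ chambers of suitable sizes by thin tubes and readjusts the sizes. The difficulty lies in reconciling repeated values with simple connectedness. To keep $m$ eigenvalues equal one must control the interaction between each of the $m(m-1)/2$ pairs of chambers, which Colin de Verdi\`ere does with one tube per pair. In a simply connected planar domain the tubes form a tree, so there are far too few of them.

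We will instead attach all the chambers to a single junction $G$, shaped so that no two of them interact. To leading order, the interaction through $G$ is given by the harmonic Bergman kernel $H_G$, that is, the kernel of the orthogonal projector of $L^2(G)$ onto the harmonic functions. Garabedian~\cite{Ga} found that this kernel need not have a fixed sign at pairs of boundary points. The core of our proof is that it can vanish, in a nondegenerate way, at all the pairs of a large set:

\begin{theorem}\label{T.junction}
For each $N\geq2$ there are analytic Jordan domains $G_s$ and distinct points $p_1(s),\dots,p_N(s)\in\pd G_s$, depending smoothly on a parameter $s=(s_{jk})_{j<k}$ in a neighborhood of $0\in\RR^{N(N-1)/2}$, such that
\[
H_{G_s}\big(p_j(s),p_k(s)\big)=s_{jk}\qquad\text{for all }j<k\,.
\]
\end{theorem}

\section{Proof of the main theorem}\label{S.main}

Steps 1--3 prove Theorem~\ref{T.junction}. They use the classical fact that on the image of a disk under a rational conformal map, which is a quadrature domain, biharmonic problems reduce to finite linear systems~\cite{Mu,Sh}. We run this reduction backwards, choosing the solution first and reading off the domain from it. Steps 4--6 prove Theorem~\ref{T.main}. There we follow the scheme of Colin de Verdi\`ere~\cite{CdV87,CdV88}, in which a topological argument turns an approximate finite-dimensional model into exact eigenvalues. The model is an interaction matrix in the sense of Helffer and Sj\"ostrand~\cite{HS}.

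To handle both problems at once, let $\lan u,v\ran$ denote $\int uv$ in the case~\eqref{plate} and $\int\nabla u\cdot\nabla v$ in the case~\eqref{buckling}. Functions in $H^2_0$ are extended by zero, and for them we put
\[
\|u\|:=\|\De u\|_{L^2}=\|\nabla^2u\|_{L^2}\,,\qquad Q_\la(u,v):=\int\De u\,\De v-\la\lan u,v\ran\,.
\]
If $G$ is a smooth bounded domain and $0\leq\la<\la_1(G)$, we call $\cG_\la$ the Green's function of $Q_\la$ on $H^2_0(G)$. By elliptic regularity~\cite{ADN}, it is smooth on $\ov G\times\ov G$ off the diagonal, and there it depends continuously, with all its derivatives, on $\la$ and on smooth deformations of $G$. We set
\[
g_\la(x,y):=-\De_x\De_y\cG_\la(x,y)\,,\qquad x\neq y\,.
\]
The operator $\De\cG_0\De$ is the orthogonal projector onto $\De H^2_0(G)$, which is the orthogonal complement of the harmonic functions. This gives Zaremba's formula $g_0=H_G$ (see~\cite{Ga}). In particular, $H_G$ is smooth up to the boundary off the diagonal.

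\subsubsection*{Step 1: A model on the half-plane}

Let $\HH\subset\CC$ be the upper half-plane. A {\em configuration}\/ consists of distinct nodes $z_1,\dots,z_n\in\HH$ and weights $\be_1,\dots,\be_n\in\CC$. It defines the antilinear operator
\[
TF(z):=\sum_{l=1}^n\frac{\ov{\be_lF(z_l)}}{(z-\bar z_l)^2}\,.
\]
The equation $F-TF=F_0$ is equivalent to the real-linear system
\begin{equation}\label{system}
y_l-\sum_{m=1}^n\frac{\ov{\be_my_m}}{(z_l-\bar z_m)^2}=F_0(z_l)\,,\qquad1\leq l\leq n\,,
\end{equation}
for the values $y_l=F(z_l)$. Suppose that this system is invertible. As $T(iF)=-iTF$, the equation $F+TF=1$ then has a unique solution too. It is the derivative $f'$ of the rational function
\[
f(z):=z+\sum_{l=1}^n\frac{\ov{\be_lf'(z_l)}}{z-\bar z_l}\,.
\]
We say that the configuration is {\em admissible}\/ if~\eqref{system} is invertible and the difference quotient
\[
f[z,w]:=\frac{f(z)-f(w)}{z-w}=1-\sum_{l=1}^n\frac{\ov{\be_lf'(z_l)}}{(z-\bar z_l)(w-\bar z_l)}
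\]
is bounded away from zero on $\ov\HH\times\ov\HH$. In that case $f$ is injective and $f'\neq0$ on~$\ov\HH$. For distinct real numbers $\xi,\xi'$ we then define $\Phi_\xi$ and $h(\xi',\xi)$ by
\begin{equation}\label{model}
\Phi_\xi-T\Phi_\xi=-\frac{2}{\pi\,\ov{f'(\xi)}\,(z-\xi)^2}\,,\qquad h(\xi',\xi):=\re\frac{\Phi_\xi(\xi')}{f'(\xi')}\,.
\end{equation}
In Step~3 we will identify $h$ as a limit of harmonic Bergman kernels. The next lemma will allow us to recognize the real multiples of $\Phi_\xi$.

\begin{lemma}\label{L.real}
Suppose that $\Phi-T\Phi=\al(z-\xi)^{-2}$, with $\al\in\CC$ and $\xi\in\RR$, and that $\Phi=O(|z|^{-3})$ at infinity. Then $\al\,\ov{f'(\xi)}$ is real.
\end{lemma}

\begin{proof}
Put $\ga_l:=\ov{\be_l\Phi(z_l)}$ and $X:=\sum_l\be_l\Phi(z_l)f'(z_l)$. The decay of $\Phi$ means that $\al+\sum_l\ga_l=0$. Substituting $f'=1-Tf'$, we get
\begin{align*}
\bar\al f'(\xi)+X&=\bar\al f'(\xi)+\sum_l\bar\ga_lf'(z_l)\\
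&=-\sum_m\ov{\be_mf'(z_m)}\bigg[\frac{\bar\al}{(\xi-\bar z_m)^2}+\sum_l\frac{\bar\ga_l}{(z_l-\bar z_m)^2}\bigg]\,.
\end{align*}
The bracket equals $\ov{\Phi(z_m)}$, so $\bar\al f'(\xi)=-X-\ov X$.
\end{proof}

\subsubsection*{Step 2: Adding the marked points one at a time}

Fix distinct real numbers $\xi_1,\dots,\xi_N$. We claim that there is a family of admissible configurations, with fixed nodes and with weights depending smoothly on $s$ near $0\in\RR^{N(N-1)/2}$, such that the map
\begin{equation}\label{claim}
s\mapsto\big(h(\xi_j,\xi_k)\big)_{j<k}
\end{equation}
has a nondegenerate zero at $s=0$, that is, a zero where its differential is invertible.

We argue by induction, starting from the empty configuration for $N=1$. Take a family for $\xi_1,\dots,\xi_{N-1}$, with parameter $s'$, nodes $z_1,\dots,z_n$ and rational function~$f_0$. After a translation we can assume that $\xi_N=0$. Put $c:=f_0'(0)\neq0$ and $r:=n+N$, and introduce new parameters $s''=(s_1,\dots,s_{N-1})$. For small $\de>0$ we keep the old nodes and weights, and add the nodes $id_1,\dots,id_r$, where
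\[
d_l:=\de^{r+1-l}\,.
\]

To choose the new weights, consider the function
\[
\Phi:=\bigg(\frac PY\bigg)',\qquad Y(z):=z\prod_{l=1}^r(z+id_l)\,,
\]
where $P$ is a polynomial of degree at most $r-1$ subject to the $r$ linear conditions
\begin{equation}\label{interp}
P(0)=i^rc\,,\qquad\Phi(z_m)=0\quad(m\leq n)\,,\qquad\Phi(\xi_j)=s_jf_0'(\xi_j)\quad(j<N)\,.
\end{equation}
When $\de=0$ we have $\Phi=z^{-r-2}\widetilde P$ with $\widetilde P:=zP'-(r+1)P$. The map $P\mapsto\widetilde P$ is an automorphism of the polynomials of degree at most $r-1$, and~\eqref{interp} prescribes $\widetilde P$ at $r$ distinct points. Hence~\eqref{interp} has a unique solution for small $\de$, and it depends smoothly on $s=(s',s'')$ and $\de$ up to $\de=0$.

Clearly $\Phi=O(|z|^{-3})$ at infinity, and
\[
\Phi(z)=\frac\al{z^2}+\sum_{l=1}^r\frac{\ga_l}{(z+id_l)^2}\,,
\]
where $-\al$ and $-\ga_l$ are the residues of $P/Y$. If $m<l$, then $d_m/d_l$ is a positive power of~$\de$. Writing $\Pi_l:=\prod_{m>l}d_m$, we therefore have
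\begin{gather*}
Y'(-id_l)=i^r(-d_l)^l\,\Pi_l\,[1+O(\de)]\,,\qquad Y(id_l)=2i^{r+1}d_l^{\,l+1}\,\Pi_l\,[1+O(\de)]\,,\\
\frac{Y'(id_l)}{Y(id_l)}=\frac{l+\frac12+O(\de)}{id_l}\,.
\end{gather*}
These error terms are smooth functions of $(s,\de)$ that vanish at $\de=0$, and so are those in the next two displays. It follows that $\al=-c/\Pi_0$ and
\[
\ga_l=\frac{(-1)^{l+1}c}{d_l^{\,l}\,\Pi_l}\,[1+O(\de)]\,,\qquad\Phi(id_l)=\frac{(2l+1)\,c}{4d_l^{\,l+2}\,\Pi_l}\,[1+O(\de)]\,.
\]
We give the node $id_l$ the weight
\begin{equation}\label{weights}
\frac{\bar\ga_l}{\Phi(id_l)}=d_l^2\,\frac{\bar c}c\,\ka_l\,[1+O(\de)]\,,\qquad\ka_l:=\frac{4(-1)^{l+1}}{2l+1}\,.
\end{equation}
Since $\Phi$ vanishes at the old nodes, the operator $T$ of the enlarged configuration satisfies the exact identity
\begin{equation}\label{exact}
\Phi-T\Phi=\al z^{-2}\,.
\end{equation}

Let us check that the enlarged configuration is admissible. By~\eqref{weights}, the coefficients of its system~\eqref{system} are smooth up to $\de=0$. At $\de=0$, the equations at the old nodes form the old system. In the equation at $id_l$, the unknowns $y_1,\dots,y_r$ attached to the new nodes appear through
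\[
y_l+\frac c{\bar c}\bigg(\frac{\ka_l}4\,\bar y_l+\sum_{m>l}\ka_m\bar y_m\bigg)\,.
\]
The system is thus block triangular, and it is invertible because $|\ka_l|<4$. So it remains invertible for small $\de$, with a smooth inverse. As the new weights vanish at $\de=0$, the quantities $f'(\xi_j)$ with $j<N$ and $h(\xi_j,\xi_k)$ with $j<k<N$ are smooth up to $\de=0$, where they take their old values.

To compute $f$, put
\[
\si_l:=\frac{\ka_l}{1-\ka_l/4}=\begin{cases}2/l&\text{for odd }l\,,\\-2/(l+1)&\text{for even }l\,,\end{cases}\qquad c_l:=\prod_{m>l}(1+\si_m)\,.
\]
Notice that $\si_l>-1$, so $c_l>0$, and that $c_l=1+\sum_{m>l}\si_mc_m$ for $0\leq l\leq r$. At $\de=0$, the equations for $y_l=f'(id_l)$ read
\[
y_l=c+\frac c{\bar c}\bigg(\frac{\ka_l}4\,\bar y_l+\sum_{m>l}\ka_m\bar y_m\bigg)\,,
\]
and their solution is $y_l=c\,c_l/(1-\ka_l/4)$. Consequently,
\begin{equation}\label{quotient}
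f[z,w]=f_0[z,w]-c\sum_{l=1}^r\si_lc_l\,\frac{d_l^2}{(z+id_l)(w+id_l)}+O(\de)
\end{equation}
uniformly for $z,w\in\ov\HH$ and small $s$, since each fraction has modulus at most~$1$.

Suppose that $f[z,w]\to0$ along a sequence with $\de\to0$ and $s$ convergent, and let $\rho:=\max\{|z|,|w|\}$. Then $\rho\to0$, for otherwise the sum in~\eqref{quotient} would tend to zero along a subsequence, against the admissibility of the old family. Hence $f_0[z,w]\to c$. We can assume that each ratio $\rho/d_l$ has a limit in $[0,\infty]$. At most one of these limits is finite and nonzero. The $l^{\mathrm{th}}$ fraction tends to $0$ if the limit is infinite, and to $-1$ if it is zero. So, for some $l$, the limit of $f[z,w]$ is either $c\,c_l$ or
\[
c\,c_l\Big(1-\frac{\si_l}{\zeta\zeta'}\Big)\qquad\text{with }\im\zeta\geq1\,,\ \im\zeta'\geq1\,.
\]
The product $\zeta\zeta'$ has modulus at least $1$ and is not a positive number, so it differs from $\si_l>-1$. Thus the limit is not zero. This contradiction proves admissibility for small $\de$, uniformly for small~$s$.

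By~\eqref{exact} and Lemma~\ref{L.real}, $\al\,\ov{f'(0)}$ is real. It is negative because $\al=-c/\Pi_0$ and, by~\eqref{quotient}, $f'(0)=c\,c_0+O(\de)$. Therefore $\Phi$ is a positive multiple of the function $\Phi_{\xi_N}$ of~\eqref{model}, and~\eqref{interp} shows that
\[
h(\xi_j,\xi_N)=s_j\cdot(\text{a positive smooth function of }s)\,,\qquad j<N\,.
\]
Finally, for small $\de$ the implicit function theorem gives a point $(s'(\de),0)$ at which $(h(\xi_j,\xi_k))_{j<k<N}$ vanishes and has an invertible differential with respect to $s'$. At this point the whole map~\eqref{claim} vanishes, and its differential is block triangular and invertible. Fixing $\de$ and translating the parameter, we obtain the claim.

\subsubsection*{Step 3: Passing to a bounded domain}

For large $\tau$, let $\DD_\tau\subset\HH$ be the disk of center $i\tau$ and radius $\tau$. With $f$ as in Step~2, $G:=f(\DD_\tau)$ is an analytic Jordan domain. We mark on its boundary the points
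\[
p_k:=f\bigg(\frac{\xi_k}{1-i\xi_k/2\tau}\bigg)\,.
\]
The holomorphic Bergman kernel of $\DD_\tau$ is
\[
K(z,w)=-\frac1{\pi(z-\bar w-iz\bar w/\tau)^2}\,,\qquad\text{so}\quad K(i\tau,w)=K(z,i\tau)=\frac1{\pi\tau^2}\,.
\]

On $\pd\DD_\tau$ we have $\bar z=S(z):=z/(1+iz/\tau)$. Hence $\bar f$ coincides there with the rational function
\[
f^*:=S+\sum_{l=1}^n\frac{\be_lf'(z_l)}{S-z_l}\,,
\]
where the sum now runs over all the nodes. Its poles are simple and lie in $\DD_\tau$, at $z_0^\tau:=i\tau$ and $z_l^\tau:=S^{-1}(z_l)$. Let $\be_l^\tau$ be the residue at $z_l^\tau$ divided by $f'(z_l^\tau)$. Then $\be_0^\tau=\tau^2/f'(i\tau)$, while for $l\geq1$ the numbers $z_l^\tau,\be_l^\tau$ are smooth in $(s,1/\tau)$ and reduce to $z_l,\be_l$ at $1/\tau=0$.

Let $\Psi,\Phi$ be holomorphic in $\DD_\tau$ and smooth up to the boundary. Define $F_\Psi$ on $G$ by $F_\Psi\circ f=\Psi/f'$, and likewise $F_\Phi$. By a change of variables, Stokes' formula and the residue theorem,
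\[
\int_GF_\Psi\ov{F_\Phi}=\int_{\DD_\tau}\Psi\ov\Phi\,,\qquad\int_GF_\Psi F_\Phi=\frac1{2i}\oint_{\pd\DD_\tau}\frac{\Psi\Phi f^*}{f'}\,dz=\pi\sum_{l=0}^n\be_l^\tau\,\Psi(z_l^\tau)\Phi(z_l^\tau)\,.
\]
Given $w\in\DD_\tau$, choose $\Phi$ so that $\re F_\Phi=H_G(\cdot,f(w))$ and $e:=\Phi(i\tau)/f'(i\tau)$ is real. The reproducing property of $H_G$, applied to $\re F_\Psi$, says that
\[
\int_{\DD_\tau}\Psi\ov\Phi+\pi\sum_{l=0}^n\be_l^\tau\,\Psi(z_l^\tau)\Phi(z_l^\tau)-\frac{2\Psi(w)}{f'(w)}
\]
has zero real part. This expression is complex-linear in $\Psi$, so it vanishes. Taking $\Psi=K(\cdot,z)$ and conjugating, we arrive at
\begin{equation}\label{disk}
\Phi(z)+e+\pi\sum_{l=1}^n\ov{\be_l^\tau\Phi(z_l^\tau)}\,K(z,z_l^\tau)=\frac{2K(z,w)}{\ov{f'(w)}}\,.
\end{equation}

Evaluate~\eqref{disk} at $z_1^\tau,\dots,z_n^\tau$, and take its real part at $i\tau$, where $\Phi(i\tau)=ef'(i\tau)$. This is a square real-linear system for $e$ and the values $\Phi(z_l^\tau)$, with coefficients that are smooth in $(s,1/\tau)$. At $1/\tau=0$ the last equation is $2e=0$ and the others reduce to~\eqref{system}, so the system is invertible for large $\tau$. Inserting its solution in~\eqref{disk}, we see that
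\[
H_G(f(z),f(w))=\re\frac{\Phi(z)}{f'(z)}
\]
extends to a smooth function of $(s,1/\tau,z,w)$ near $(0,0,\xi_j,\xi_k)$ whenever $j\neq k$. By~\eqref{model}, its value at $(s,0,\xi_j,\xi_k)$ is $h(\xi_j,\xi_k)$.

By Step~2 and the implicit function theorem, the map $s\mapsto(H_G(p_j,p_k))_{j<k}$ has a nondegenerate zero if $\tau$ is large. Using its components as new parameters near this zero, we obtain Theorem~\ref{T.junction}.

\subsubsection*{Step 4: Definition of the domains}

We will need a standard continuity property of the spectrum. For open subsets of a fixed large disk $B$, write $\Om_j\to\Om$ if $|\Om_j\setminus\Om|\to0$ and every compact subset of $\Om$ is eventually contained in $\Om_j$. Let $\cH$ be $L^2(B)$ or $H^1_0(B)$, with the scalar product $\lan\cdot,\cdot\ran$. Define $\cS_\Om F\in H^2_0(\Om)$ by requiring that $Q_0(\cS_\Om F,v)=\lan F,v\ran$ for all $v\in H^2_0(\Om)$. Then $\cS_\Om$ is a compact self-adjoint operator on $\cH$ whose nonzero eigenvalues are $1/\la_k(\Om)$.

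\begin{lemma}\label{L.conv}
Let $\Om$ be a finite disjoint union of Lipschitz domains whose closures meet in finite sets. If $\Om_j\to\Om$, then $\cS_{\Om_j}\to\cS_\Om$ in norm. In particular, the eigenvalues and the projectors onto isolated groups of them converge.
\end{lemma}

\begin{proof}
Let $F_j\to F$ weakly in $\cH$. The functions $\cS_{\Om_j}F_j$ are bounded in $H^2_0(B)$. Any weak limit point $u$ vanishes almost everywhere outside $\Om$. Thus $u$ and $\nabla u$ have zero trace on the boundary of each component, and $u\in H^2_0(\Om)$. Testing against $C^\infty_c(\Om)$ gives $u=\cS_\Om F$. By Rellich's theorem, $\cS_{\Om_j}F_j\to\cS_\Om F$ strongly in $\cH$. As $\cS_\Om$ is compact, this implies convergence in norm.
\end{proof}

We can assume that $N\geq2$. Take the domains $G_s$ of Theorem~\ref{T.junction}. By thickening disjoint arcs that go from the marked points to infinity, we get unbounded domains $U_1,\dots,U_N$ with disjoint closures and the following properties. First, $\ov{U_k}\cap\ov{G_0}=\{p_k(0)\}$. Second, near $p_k(0)$ the set $U_k$ coincides with a disk whose curvature exceeds the absolute curvature of $\pd G_0$. Third, far away $U_k$ is a sector, and these sectors have disjoint closed sets of directions.

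Let $I_k(s)$ be the orientation-preserving isometry that takes $p_k(0)$ and the normal to $\pd G_0$ there to $p_k(s)$ and the normal to $\pd G_s$. We fix $\eta>0$ so small that the following holds whenever $\max|s_{jk}|\leq\eta$: if each $\ov{U_k}$ is dilated about $p_k(0)$ by a factor in $[1-\eta,1+\eta]$ and then moved by $I_k(s)$, the resulting sets are disjoint and meet $\ov{G_s}$ only at the points $p_k(s)$. We also ask that all these $G_s$ have a common point.

Theorem~\ref{T.main} is invariant under scaling, so we can multiply $\mu_1,\dots,\mu_N,\La$ by a small constant. Since $g_0=H_{G_s}$, this lets us assume that
\begin{equation}\label{static}
\la_1(G_s)>\La\,,\qquad\big|g_\la(p_j(s),p_k(s))-s_{jk}\big|\leq\frac\eta2
\end{equation}
for $0\leq\la\leq\La$ and $\max|s_{jk}|\leq\eta$.

Next we build the chambers. As $\La<\Theta\mu_1$, there is a smooth simply connected domain $D_k$ with $\la_1(D_k)=\mu_k$ and $\la_2(D_k)>\La$, and we can place it well inside~$U_k$. We enlarge it by a thin tongue within $U_k$ that ends at $p_k(0)$, with a tip more curved than $\pd U_k$. Then we approximate the new boundary in $C^2$ by an analytic curve. By Lemma~\ref{L.conv}, the first two eigenvalues change as little as we wish, so the first one is still simple.

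The first eigenfunction $\vp$ of the resulting domain $W_k$ is analytic up to the boundary~\cite{MN}. It satisfies the Rellich identity
\[
\int_{\pd W_k}(x\cdot\nu)(\De\vp)^2=d\,\la_1(W_k)\,\lan\vp,\vp\ran\,,
\]
with $d=4$ for~\eqref{plate} and $d=2$ for~\eqref{buckling}. Hence $\De\vp$ has only finitely many zeros on $\pd W_k$. After a small rigid motion, we can therefore assume that $W_k\subset U_k$, that $\pd W_k$ is tangent to $\pd G_0$ at $p_k(0)$, and that $\De\vp(p_k(0))\neq0$.

For small $t_k$, dilate $W_k$ about $p_k(0)$ so that its first eigenvalue is exactly $\mu_k+t_k$, and then apply $I_k(s)$. If the above approximations are fine enough, the dilation factor lies in $[1-\eta,1+\eta]$ and the second eigenvalue exceeds $\La$. From now on $W_k$ stands for this domain, and we write $G$ and $p_k$ for $G_s$ and $p_k(s)$. Let $\vp_k$ be the first eigenfunction of $W_k$, normalized by
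\[
\lan\vp_k,\vp_k\ran=1\,,\qquad\De\vp_k(p_k)>0\,.
\]

Denoting by $B_k$ the disk of center $p_k$ and small radius $\ep$, we define
\[
\Om^k:=G\cup B_k\cup W_k\,,\qquad\Om:=\bigcup_{k=1}^N\Om^k\,.
\]
These are simply connected Lipschitz domains. The parameters will range over the box
\begin{equation}\label{box}
|t_k|\leq\ep^{3/2}\,,\qquad|s_{jk}|\leq\eta\ \text{ if }\mu_j=\mu_k\,,\qquad s_{jk}=0\ \text{ if }\mu_j\neq\mu_k\,.
\end{equation}
All the estimates below are uniform on this box. As $\ep\to0$, along any convergent sequence of parameters $\Om^k$ and $\Om$ converge to the disjoint union of the junction and their chambers. By Lemma~\ref{L.conv}, for small $\ep$ we then have
\begin{equation}\label{rough}
\la_k(\Om)=\mu_k+o(1)\quad(k\leq N)\,,\qquad\la_{N+1}(\Om)>\La\,.
\end{equation}
Likewise, $\om_k:=\la_1(\Om^k)=\mu_k+o(1)$, $\la_2(\Om^k)>\La$, and a normalized first eigenfunction of $\Om^k$ differs from $\vp_k$ by $o(1)$ in~$\cH$.

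\subsubsection*{Step 5: Interaction between the chambers}

Let $v\in H^2_0(\Om)$, and let $\ga$ be either of the curves $\pd G$ and $\pd W_k$. The traces of $v$ and $\nabla v$ vanish on the part of $\ga$ whose distance to $p_k$ is between $\ep$ and $2\ep$. The Poincar\'e and trace inequalities, rescaled to the disk of radius $2\ep$, then give
\begin{equation}\label{trace}
\int_{\ga\cap B_k}|\nabla v|\leq C\ep\|v\|\,,\qquad\int_{\ga\cap B_k}|v|\leq C\ep^2\|v\|\,.
\end{equation}
We set $m_k(v):=\int_{\pd G\cap B_k}\pd_\nu v$, normals being always exterior to the domain over whose boundary we integrate.

We first study a single chamber. For $v\in H^2_0(\Om^k)$, integration by parts and~\eqref{trace} yield
\begin{align*}
L(v):=Q_{\mu_k+t_k}(\vp_k,v)&=\int_{\pd W_k}\big(\De\vp_k\,\pd_\nu v-v\,\pd_\nu\De\vp_k\big)\\
&=\De\vp_k(p_k)\int_{W_k}\De v+O(\ep^2)\|v\|\,.
\end{align*}
Now $\int_{\Om^k}\De v=0$ and $\int_G\De v=m_k(v)$. Besides, $B_k\setminus(G\cup W_k)$ has area $O(\ep^3)$ because the two boundaries are tangent. Therefore
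\begin{equation}\label{L}
L(v)=-\De\vp_k(p_k)\,m_k(v)+O(\ep^{3/2})\|v\|\,.
\end{equation}

Let $V:=\{v\in H^2_0(\Om^k):\lan v,\vp_k\ran=0\}$. The norm of $L$ on $V$ is comparable to~$\ep$. Indeed, the upper bound follows from~\eqref{trace}. For the lower bound, take $v(x)=\ep\chi((x-p_k)/\ep)$, where $\chi$ is a test function in the unit disk whose normal derivative has integral $1$ along the diameter tangent to $\pd G$. Then $\|v\|=O(1)$ and $m_k(v)=\ep+o(\ep)$. As $L(\vp_k)=0$, we can replace $v$ by $v-\lan v,\vp_k\ran\vp_k\in V$.

Write the first eigenfunction of $\Om^k$ as $\psi_k=\vp_k+w_k$ with $w_k\in V$. The eigenvalue equation, tested against $V$ and against $\vp_k$, becomes
\[
Q_{\om_k}(w_k,v)=-L(v)\quad(v\in V)\,,\qquad\om_k=\mu_k+t_k+L(w_k)\,.
\]
By the last assertion of Step~4, $\|v\|^2\geq[\La-o(1)]\lan v,v\ran$ on $V$. Hence $Q_{\om_k}(v,v)$ is comparable to $\|v\|^2$ on this space. It follows that $\|w_k\|$ is comparable to $\ep$, and that $-L(w_k)=Q_{\om_k}(w_k,w_k)$ is comparable to $\ep^2$. In view of~\eqref{L},
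\begin{equation}\label{single}
\|w_k\|\leq C\ep\,,\qquad\om_k=\mu_k+t_k+O(\ep^2)\,,\qquad\frac{\ep^2}C\leq M_k:=m_k(w_k)\leq C\ep^2\,.
\end{equation}

In $G$ we have $\psi_k=w_k$, and Green's representation formula reads
\[
\psi_k(x)=\int_{\pd G\cap B_k}\big(w_k\,\pd_{\nu_y}\De_y\cG_{\om_k}(x,y)-\pd_\nu w_k\,\De_y\cG_{\om_k}(x,y)\big)\,.
\]
By~\eqref{trace} and~\eqref{single}, on the part of $\ov G$ outside any fixed neighborhood of $p_k$ this gives
\begin{equation}\label{far}
\psi_k=-M_k\,\De_y\cG_{\om_k}(\cdot,p_k)+O(\ep^3)\quad\text{in the }C^3\text{ norm}\,.
\end{equation}

We can now regard $\psi_k$ as an approximate eigenfunction of $\Om$. Let $\chi_k$ be a cutoff function equal to $1$ near $\ov{W_k}$ and to $0$ near the other chambers. If $v\in H^2_0(\Om)$, then $\chi_kv\in H^2_0(\Om^k)$, so $Q_{\om_k}(\psi_k,v)=Q_{\om_k}(\psi_k,(1-\chi_k)v)$. Integrating by parts in $G$ and using~\eqref{trace} and~\eqref{far}, we find that
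\begin{align}
Q_{\om_k}(\psi_k,v)&=\sum_{j\neq k}\int_{\pd G\cap B_j}\big(\De\psi_k\,\pd_\nu v-v\,\pd_\nu\De\psi_k\big)\notag\\
&=M_k\sum_{j\neq k}g_{\om_k}(p_j,p_k)\,m_j(v)+O(\ep^4)\|v\|=O(\ep^3)\|v\|\,.\label{residual}
\end{align}
For $j\neq k$, the function $\psi_k$ vanishes on $W_j$. Taking $v=w_j$, we thus get
\begin{equation}\label{inter}
Q_{\om_k}(\psi_k,\psi_j)=M_jM_k\,g_{\om_k}(p_j,p_k)+O(\ep^5)\,.
\end{equation}
The functions $\psi_j$ and $\psi_k$ overlap only in $G$, where both are $O(\ep)$ in $H^2$. By~\eqref{far}, near each point of $\ov G$ one of them is $O(\ep^2)$ in $C^1$. Hence
\begin{equation}\label{gram}
\lan\psi_j,\psi_k\ran=O(\ep^3)\quad(j\neq k)\,,\qquad\lan\psi_k,\psi_k\ran=1+O(\ep^2)\,.
\end{equation}

\subsubsection*{Step 6: Prescription of the eigenvalues}

Let $\mu$ be one of the values in our list, and let $J:=\{k:\mu_k=\mu\}$. Call $\Pi$ the orthogonal projector of $\cH$ onto the span of the eigenfunctions of $\Om$ with indices in $J$, and put $e_k:=\psi_k/\lan\psi_k,\psi_k\ran^{1/2}$ for $k\in J$. By~\eqref{rough}, $|\la_i(\Om)-\om_k|\geq\la_i(\Om)/C$ for all $i\notin J$. Expanding~\eqref{residual} in eigenfunctions, we infer that
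\[
\|e_k-\Pi e_k\|=O(\ep^3)\,.
\]
Consider the symmetric matrices, indexed by $J$,
\[
\Gamma_{jk}:=\lan\Pi e_j,\Pi e_k\ran\,,\qquad E_{jk}:=Q_\mu(\Pi e_j,\Pi e_k)\,,\qquad A:=\Gamma^{-1/2}E\,\Gamma^{-1/2}\,.
\]
By~\eqref{gram}, $\Gamma=I+O(\ep^3)$. So the functions $\Pi e_k$ are a basis of the range of $\Pi$, and the eigenvalues of $A$ are exactly the numbers $\la_k(\Om)-\mu$ with $k\in J$.

We also have $E_{jk}=Q_\mu(e_j,e_k)+O(\ep^6)$ and $\om_k-\mu=O(\ep^{3/2})$. Thus~\eqref{single}, \eqref{inter} and~\eqref{gram} give
\[
A_{kk}=t_k+O(\ep^2)\,,\qquad A_{jk}=M_jM_k\big[g_{\om_k}(p_j,p_k)+O(\ep^{1/2})\big]\quad(j<k)\,.
\]
Fix a small enough $\ep$. Recalling~\eqref{static}, we conclude that on the faces of the box~\eqref{box}
\begin{equation}\label{signs}
\pm A_{kk}>0\ \text{ if }t_k=\pm\ep^{3/2}\,,\qquad\pm A_{jk}>0\ \text{ if }s_{jk}=\pm\eta\,.
\end{equation}

It remains to make the boundary analytic. Take the Riemann map of the unit disk onto $\Om$ that sends $0$ to the common point of the domains $G_s$, with positive derivative. For $0<\rho\leq1$, let $\Om_\rho$ be the image of the disk of radius $\rho$. This is an analytic Jordan domain when $\rho<1$. By Carath\'eodory's kernel theorem~\cite{Po}, the Riemann map and its inverse depend continuously on $(s,t)$, locally uniformly. Hence $\Om_\rho$ depends continuously on $(s,t,\rho)$ in the sense of Step~4, up to and including $\rho=1$.

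Define $A$ by the same formulas and with the same functions $e_k$, but using the projector $\Pi$ of $\Om_\rho$. By Lemma~\ref{L.conv}, applied to $\Om^k$ and to $\Om_\rho$, this matrix is well defined and continuous in $(s,t,\rho)$ for $\rho$ close to~$1$. Its eigenvalues are $\la_k(\Om_\rho)-\mu$ with $k\in J$. By compactness, we can fix $\rho<1$ so that~\eqref{signs} still holds for every $\mu$, and $\la_{N+1}(\Om_\rho)>\La$ on the whole box.

As $\mu$ runs over the distinct values of the list, the entries $A_{jk}$ with $j\leq k$ are as many as the coordinates of the box, and each of them takes opposite signs on the corresponding pair of faces. The Poincar\'e--Miranda theorem~\cite{Mi} states that such continuous functions have a common zero. At that point all the matrices $A$ vanish, so $\la_k(\Om_\rho)=\mu_k$ for $1\leq k\leq N$. This completes the proof of Theorem~\ref{T.main}.

\section{Applications}\label{S.appl}

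We begin with the Stokes operator. We then give two refinements of Theorem~\ref{T.main}, both obtained by attaching one more chamber to the junction.

\subsection{The Stokes operator}

The Stokes eigenvalues of a bounded planar domain are those of the problem
\[
-\De v+\nabla p=\la v\,,\qquad\operatorname{div}v=0\quad\text{in }\Om\,,\qquad v|_{\pd\Om}=0\,.
\]
Theorem~\ref{T.Stokes} is contained in the following statement, where $\Theta$ is the constant of the buckling problem.

\begin{proposition}
Theorem~\ref{T.main} holds for the Stokes eigenvalues. In particular, for any positive integers $n_1,\dots,n_l$ there is an analytic Jordan domain whose first $l$ distinct Stokes eigenvalues have multiplicities $n_1,\dots,n_l$.
\end{proposition}

\begin{proof}
If $\Om$ is smooth and simply connected, the map $u\mapsto v:=(-\pd_2u,\pd_1u)$ is a bijection of $H^2_0(\Om)$ onto the divergence-free fields in $H^1_0(\Om,\RR^2)$. It satisfies $\int|\nabla v|^2=\int(\De u)^2$ and $\int|v|^2=\int|\nabla u|^2$. So, as is well known (see e.g.~\cite{Ke}), the Stokes eigenvalues coincide with those of~\eqref{buckling}. For the last assertion, choose $l$ increasing values in $[1,\Theta)$ and repeat the $i^{\mathrm{th}}$ one $n_i$ times. The bound on $\la_{N+1}$ ensures that the last multiplicity is exact too.
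\end{proof}

\subsection{Prescribing the area}

For the Laplacian on a closed manifold, Lohkamp~\cite{Lo} showed that the volume can be prescribed together with finitely many eigenvalues. For a plate the area cannot be too small, but all large values are allowed.

\begin{proposition}\label{P.area}
Under the hypotheses of Theorem~\ref{T.main}, let $D_k$ be smooth simply connected domains with $\la_1(D_k)=\mu_k$ and $\la_2(D_k)>\La$. Then $\Om$ can be taken to have any given area $a>\sum_k|D_k|$.
\end{proposition}

\begin{proof}
We use a junction with $N+1$ marked points and set $s_{k,N+1}=0$. The rescaling in Step~4 multiplies $a$ and $|D_k|$ by a factor that is as large as we wish, while $G_s$ and $\eta$ stay fixed. We can thus build $W_1,\dots,W_N$ so that, at $t=0$, the number $a':=a-\sum_k|W_k|$ satisfies $\eta a'>2\max_s|G_s|$. At the last marked point we attach a smooth chamber $W_{N+1}$ of area $a'$, and we dilate it by a factor $1+t_{N+1}$ with $|t_{N+1}|\leq\eta$. We take it so long and thin that its first eigenvalue always exceeds~$\La$.

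This chamber does not affect~\eqref{rough}. It only adds the term $j=N+1$ to the sums in~\eqref{residual}, and this term is $O(\ep^3)\|v\|$ and vanishes for $v=w_1,\dots,w_N$. Hence~\eqref{signs} remains valid. For small $\ep$ and $\rho$ close to $1$, the continuous function $|\Om_\rho|-a$ has the sign of $t_{N+1}$ on the faces $t_{N+1}=\pm\eta$. We conclude by applying the Poincar\'e--Miranda theorem with this additional function and variable.
\end{proof}

\subsection{Prescribing eigenvalues higher in the spectrum}

The prescribed values need not be the lowest ones. They can be inserted among the eigenvalues of any given plate, which are displaced arbitrarily little.

\begin{proposition}
Under the hypotheses of Theorem~\ref{T.main}, let $D$ be a smooth, bounded, simply connected domain that does not have any of the numbers $\mu_1,\dots,\mu_N,\La$ as an eigenvalue. Let $q$ be the number of its eigenvalues below $\La$. Then there is an analytic Jordan domain whose spectrum in $[0,\La]$ consists of $\mu_1,\dots,\mu_N$ and of $q$ further eigenvalues, which are as close as desired to $\la_1(D),\dots,\la_q(D)$.
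\end{proposition}

\begin{proof}
We attach an additional chamber as in Proposition~\ref{P.area}. This time it is a copy of $D$ with a thin tongue, and it is not dilated. By Lemma~\ref{L.conv}, $\Om$ has $N+q$ eigenvalues in $[0,\La]$. Of these, $N$ are close to $\mu_1,\dots,\mu_N$, and the other $q$ are close to those of $D$, hence at a fixed distance from every~$\mu_k$. Steps~5 and~6 then apply if $\Pi$ is taken to be the projector onto the eigenvalues near~$\mu$.
\end{proof}

\end{document}
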